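\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\Mb}{\overline{M}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Sym}{\operatorname{Sym}}

\begin{document}
\title{Rings of Siegel modular forms of slope $12$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X_g$ be the perfect cone compactification of the moduli space of complex principally polarized abelian varieties of dimension $g$, with Hodge class $\lambda$ and boundary $D$.
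We prove that $12\lambda-D$ is semiample for every $g$, so that the ring of Siegel modular forms of slope $12$ is finitely generated.
This was known for $g\le 11$.
We also answer a question of Keel: for $g\ge3$, the curves of $\psi$-degree zero on $\Mb_{g,1}$ cannot be contracted in the category of algebraic spaces.
\end{abstract}
\maketitle

\section{Introduction}

We work over $\bC$ and write $\ee(x)=\exp(2\pi ix)$.
Let $F=\sum_Ta(T)\ee(\operatorname{tr}T\tau)$ be a Siegel modular form for $\Gamma_g=\mathrm{Sp}_{2g}(\bZ)$.
We say that $F$ has \emph{order at least $m$} if ${}^txTx\ge m$ whenever $a(T)\neq0$ and $0\ne x\in\bZ^g$.
Let $M_k^{(m)}$ be the space of such forms of weight $k$. We call
\[
R_g=\bigoplus_{m\ge0}M_{12m}^{(m)}
\]
the ring of modular forms of \emph{slope $12$}.
Like a symbolic Rees algebra, it is cut out by vanishing conditions, and there is no formal reason for it to be Noetherian.

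The ring $R_g$ has a geometric meaning.
Let $X_g$ be the perfect cone compactification of the moduli space $A_g$ of principally polarized abelian varieties.
Let $\lambda$ be the Hodge class and $D$ the boundary class of the moduli stack, and put
\[
L=12\lambda-D .
\]
Then $R_g$ is the section ring of $L$.
Building on work of Weissauer~\cite{We}, Shepherd-Barron~\cite{SB} proved that $a\lambda-D$ is nef exactly when $a\ge12$, and ample exactly when $a>12$.
The class $L$ has degree zero on the $j$-line swept out by $E\times A'$, where the elliptic curve $E$ varies and $A'$ is fixed.
For $g\ge2$ it is nef and big, so $R_g$ is finitely generated if and only if $L$ is semiample \cite[Theorem~2.3.15]{La}.

Shepherd-Barron showed that $L$ is semiample in positive characteristic, where Keel's theorem~\cite{Ke} is available, and in characteristic $0$ for $g\le11$.
For $g\ge12$ the canonical class $(g+1)\lambda-D$ is positive on the $j$-lines, and the base point free theorem no longer applies.
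As far as we know, this range has remained open. Our main theorem settles it.

\begin{Theorem}\label{main}
For every $g\ge1$, the class $12\lambda-D$ is semiample on $X_g$.
In particular, $R_g$ is finitely generated over $\bC$.
\end{Theorem}

The fibers of the resulting contraction are the sets described in Definition~\ref{fiber}: it forgets the factors of genus one and nothing else.
By Alexeev--Brunyate~\cite{AB}, the Torelli map extends to a morphism $\Mb_g\to X_g$, and $L$ pulls back to $12\lambda-\delta_{\rm irr}$.
Hence we obtain the following statement, whose case $g\le11$ is in Gibney~\cite{Gi}.

\begin{Corollary}
The class $12\lambda-\delta_{\rm irr}$ is semiample on $\Mb_g$ for every $g\ge2$.
\end{Corollary}

One step of our approach parallels Kurano's work on space monomial primes \cite[Theorem~3.1 and Lemma~3.3]{Ku}.
He decides finite generation by restricting the critical divisor class to the infinitesimal neighborhoods of a contracted $\mathbb{P}^1$.
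In characteristic $0$, roots of units lift uniquely through nilpotent ideals.
Thus, if the class is trivial on the curve and semiample, it is trivial on all these neighborhoods, and taking powers cannot remove an obstruction.
In a similar spirit, we look for an exact trivialization of $L$ near the $j$-lines.
We construct one from the discriminant and the Eisenstein series $E_2$.

For curves of genus two, the first infinitesimal neighborhood does carry an obstruction, and it settles a second problem.
Kontsevich~\cite{Kon} and Looijenga~\cite{Lo} studied the topological quotient of $\Mb_{g,1}$ obtained by collapsing the curves on which the cotangent class $\psi$ has degree zero.
Keel showed that the quotient map is not a morphism of schemes for $g\ge3$.
He asked whether it is a morphism of algebraic spaces, that is, whether $\psi$ is ``endowed with a map'' \cite[Introduction]{Ke0}.
Choi~\cite{Ch} extended Keel's result on semiampleness to many other nef classes.

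\begin{Theorem}\label{keel}
Let $g\ge3$, and let $f$ be a holomorphic map from $\Mb_{g,1}$ to a complex space.
If $f$ contracts every curve of $\psi$-degree zero, then it contracts a curve of positive $\psi$-degree.
In particular, Keel's question has a negative answer.
\end{Theorem}

The bound on $g$ is sharp, since $\psi$ is semiample for $g\le2$ (see \cite[Section~4]{Ch}).

The paper is arranged as follows.
In Section~2 we recall the structure of $X_g$ and split off the factors of genus one of its points.
In Section~3 we show that $L$ is big on every subvariety whose general point has no such factor.
In Section~4 we trivialize $L$ near the fibers and prove Theorem~\ref{main}.
Section~5 contains the proof of Theorem~\ref{keel}.

\section{Factors of genus one}

For symmetric matrices we write $\langle p,Y\rangle=\operatorname{tr}(pY)$ and $p[x]={}^txpx$. Put
\[
\cR_g=\{p\in\Sym_g(\mathbb{R})\mid p[x]\ge1\text{ for all }0\ne x\in\bZ^g\}.
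\]
Its elements are positive definite.
For $p\in\cR_g$, let $\sigma(p)$ be the cone spanned by the matrices $x\,{}^tx$ with $x\in\bZ^g$ and $p[x]=1$.
We call these $x$ the \emph{vectors} of the cone.
The cones $\sigma(p)$ are the \emph{perfect cones}, and $p$ can always be chosen rational.
They form a fan whose support contains every positive definite matrix and every rational positive semidefinite matrix.
On this support we define
\[
\phi(Y)=\min_{p\in\cR_g}\langle p,Y\rangle .
\]
The minimum is attained at $p$ if $Y\in\sigma(p)$.
If $Y\ge Y'$, that is, if $Y-Y'$ is positive semidefinite, then $\phi(Y)\ge\phi(Y')$.

Let $\bH_g$ be the Siegel upper half space.
For $\tau\in\bH_g$, let $A_\tau$ be the principally polarized abelian variety with lattice $\bZ^g+\tau\bZ^g$.
We regard the vectors of a cone as elements of $\bZ^g\subset H_1(A_\tau,\bZ)$.
We use the following standard description of the normal projective variety $X_g$ (see \cite{AMRT}, \cite[Chapter~IV]{FC}).

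\begin{enumerate}
\item[(A)]
A perfect cone $\sigma$ defines an affine toric variety with torus $\Sym_g(\bC)/\Sym_g(\bZ)$.
Let $U_\sigma$ be the interior of the closure of $\bH_g/\Sym_g(\bZ)$ in it.
The charts $U_\sigma$ are \'etale over the moduli stack and cover it.
In particular, $U_\sigma\to X_g$ is locally a quotient by a finite group.
\item[(B)]
The points of $U_\sigma$ on the closed orbit are the limits $[\sigma,\tau]=\lim_{s\to\infty}(\tau+isY)$, where $\tau\in\bH_g$ and $Y$ is in the relative interior of $\sigma$.
Such a point depends only on $\tau$ modulo the complex span $\sigma_\bC$.
Two points $[\sigma,\tau]$ and $[\tilde\sigma,\tilde\tau]$ have the same image in $X_g$ if and only if some $\gamma\in\Gamma_g$ carries the vectors of $\sigma$ to those of $\tilde\sigma$ and satisfies $\gamma\tau\in\tilde\tau+\tilde\sigma_\bC$.
Near the two points, all identifications in $X_g$ come from finitely many local isomorphisms induced by such $\gamma$.
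\item[(C)]
The bundle $\lambda$ is trivial on $U_\sigma$, with the usual automorphy factor $j(\gamma,\tau)$.
Let $p$ be a rational symmetric matrix with $p[x]=1$ for all vectors $x$ of $\sigma$.
If $mp$ is integral, then $\ee(m\langle p,\tau\rangle)$ generates $\mathcal{O}(-mD)$ on $U_\sigma$.
\end{enumerate}

We regard $\lambda$, $D$ and $L$ as $\bQ$-line bundles on $X_g$. The class $\lambda$ is nef.

\begin{Theorem}[Shepherd-Barron~\cite{SB}]\label{ample}
The class $a\lambda-D$ is ample on $X_g$ for $a>12$. In particular, $L$ is nef.
\end{Theorem}

Since $\sigma(p)\oplus\sigma(p')=\sigma(p\oplus p')$, the block sum of matrices defines a morphism
\[
\mu:X_a\times X_b\longrightarrow X_{a+b}.
\]
Each of $\lambda$, $D$, $L$ pulls back to the sum of the corresponding classes of the two factors.
Hence $\mu$ is finite by Theorem~\ref{ample}.
We use the letter $\mu$ also for more than two factors.
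On the $j$-line $X_1$, the discriminant $\Delta=\eta^{24}$ trivializes $L$.
We put $P_g=\mu(X_1\times X_{g-1})$, where $X_0$ is a point and $P_0=\emptyset$.

\begin{Lemma}\label{unique}
Every $x\in X_g$ has the form $\mu(a_1,\dots,a_r,x')$ with $a_i\in X_1$ and $x'\in X_{g-r}\setminus P_{g-r}$.
Given two such expressions, represent them by block diagonal pairs $[\sigma,\tau]$ and $[\tilde\sigma,\tilde\tau]$.
Then every $\gamma$ as in {\rm(B)} matches the blocks of the $a_i$ up to order, and matches the last blocks.
In particular, $r$ and $x'$ depend only on $x$.
\end{Lemma}

\begin{proof}
Existence follows by induction on $g$.

Call an elliptic factor $E$ of the polarized variety $A_\tau$ \emph{compatible} if every vector of $\sigma$ lies in $H_1(E,\bZ)$ or in its orthogonal complement.
The first $r$ blocks give compatible factors.
The decomposition of a principally polarized abelian variety into indecomposable ones is unique \cite[Section~4.3]{BL}.
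So any other elliptic factor $E$ is a factor of the last block.

Suppose that this $E$ is compatible.
Restrict a form $p$ with $\sigma=\sigma(p)$ to the primitive lattices spanned by the vectors in $H_1(E,\bZ)$ and by the remaining vectors of the last block.
We see that each of these two sets of vectors spans a perfect cone.
A symplectic basis adapted to the splitting then shows $x'\in P_{g-r}$, a contradiction.
Thus the compatible factors are exactly the first $r$ blocks.

The elements of $\tilde\sigma_\bC$ are block diagonal, so we may replace $\tilde\tau$ by $\gamma\tau$.
Then $\gamma$ induces an isomorphism $A_\tau\to A_{\tilde\tau}$ which matches the vectors.
It therefore matches the compatible factors and their complements.
\end{proof}

\begin{Definition}\label{fiber}
A \emph{fiber} is a subset of $X_g$ of the form $\mu(X_1^r\times\{x'\})$ with $x'\in X_{g-r}\setminus P_{g-r}$.
A \emph{line} is a curve $\mu(X_1\times\{y\})$ with $y\in X_{g-1}$.
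\end{Definition}

By Lemma~\ref{unique}, the fibers form a partition of $X_g$.
Every line lies in a fiber, and any two distinct points of a fiber are joined by a chain of lines.

\section{Positivity outside the product locus}

The goal of this section is the following refinement of Theorem~\ref{ample}.

\begin{Proposition}\label{big}
Let $V\subset X_g$ be an irreducible subvariety of positive dimension which is not contained in $P_g$.
Then $L^{\dim V}\cdot V>0$.
\end{Proposition}

We need two lemmas.
The first uses products of theta constants over torsion points, a device that goes back to Weissauer~\cite{We}.

\begin{Lemma}\label{forms}
Let $B=A_{\tau'}$ be a principally polarized abelian variety of dimension $d\ge2$ without elliptic factors.
Then there is a modular form $F$ for $\Gamma_d$, of weight $k$ and order at least $m$, such that $k<12m$ and $F(\tau')\neq0$.
\end{Lemma}

\begin{proof}
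Let $n$ be even and put $N=8n^2$.
For $a,b\in(\frac1n\bZ)^d$, put
\[
\theta_{a,b}(\tau)=\sum_{x\in\bZ^d+a}\ee\left(\tfrac12\tau[x]+{}^txb\right).
\]
The power $\theta_{a,b}^N$ depends only on $(a,b)$ modulo $\bZ^{2d}$.
By the theta transformation formula \cite{Ig}, the group $\Gamma_d$ permutes these $n^{2d}$ functions in weight $N/2$.
Suppose that exactly $\nu$ of them vanish at $\tau'$.
Let $F$ be their elementary symmetric function of degree $n^{2d}-\nu$.
Then $F(\tau')\ne0$, and $F$ has weight $k=N(n^{2d}-\nu)/2$.

Let $\xi\in\bZ^d$ be primitive, and let $\|\cdot\|$ denote the distance to $\bZ$.
Every Fourier index $T$ of $\theta_{a,b}$ satisfies $T[\xi]\ge\frac12\|{}^ta\xi\|^2$.
This lower bound is at most $1/8$.
Its mean over all $(a,b)$ is $\frac1{24}+\frac1{12n^2}$, because ${}^ta\xi$ is equidistributed in $\frac1n\bZ/\bZ$.
Hence $F$ has order at least
\[
m=N\left(\frac{n^{2d}}{24}+\frac{n^{2d-2}}{12}-\frac{\nu}{8}\right),
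\qquad\text{and}\qquad 12m-k=N(n^{2d-2}-\nu).
\]

Now $\nu$ is the number of $n$-torsion points on a fixed theta divisor $\Theta\subset B$.
By Raynaud's theorem~\cite{Ra}, the torsion points of $\Theta$ lie in finitely many translates of abelian subvarieties contained in $\Theta$.
A translate of codimension one would be a component of $\Theta$.
The components of $\Theta$ are the inverse images of the theta divisors of the indecomposable factors of $B$ \cite[Section~4.3]{BL}.
Those divisors are ample, so such a component would give an elliptic factor.
Therefore $\nu=O(n^{2d-4})$, and $12m>k$ for large even $n$.
\end{proof}

\begin{Lemma}\label{ineq}
Let $g=r+d+h$ and $p_0\in\cR_h$. Suppose $0<\epsilon\le1$ and $2p_0\ge\epsilon gI_h$. Let
\[
Y=\begin{pmatrix}Y_1&Z\\{}^tZ&Y_2\end{pmatrix},\qquad Y_1=\diag(y_1,\dots,y_r,Y')
\]
be positive definite, where $Y'$ has size $d$, and put $Y^*=Y_2-{}^tZY_1^{-1}Z$.
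For $i\le r$, choose $n(i)\in\{1,\dots,h\}$, and let $\alpha_i$ be the fractional part of $Z_{i,n(i)}/y_i$. Then
\[
\phi(Y)\le\sum_{i=1}^ry_i\left(1-\frac\epsilon2\alpha_i(1-\alpha_i)\right)+\phi(Y')+\langle p_0,Y^*\rangle .
\]
\end{Lemma}

\begin{proof}
Take $p'\in\cR_d$ with $\langle p',Y'\rangle=\phi(Y')$.
For $x=(a,b,c)\in\bZ^r\times\bZ^d\times\bZ^h$, put $\bar c=c-{}^tZY_1^{-1}\binom ab$, and let $s_i$ be the $n(i)$th entry of $\bar c$.
Define quadratic forms
\[
Q_i=(s_i+\alpha_ia_i)(s_i+\alpha_ia_i-a_i),\qquad
p[x]=\sum_{i=1}^r\left(a_i^2+\frac\epsilon2(Q_i-s_i^2)\right)+p'[b]+p_0[\bar c].
\]
The change of coordinates $(a,b,c)\mapsto(a,b,\bar c)$ turns $Y$ into $\diag(y_1,\dots,y_r,Y',Y^*)$.
Also $Q_i-s_i^2=(2\alpha_i-1)a_is_i-\alpha_i(1-\alpha_i)a_i^2$.
Hence $\langle p,Y\rangle$ is the right hand side of the asserted inequality, and it suffices to show $p\in\cR_g$.

Let $x\neq0$. If $(a,b)=0$, then $p[x]=p_0[c]\ge1$.
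In general, $p_0[\bar c]\ge\frac\epsilon2\sum s_i^2$ and $Q_i\ge-a_i^2/4$, so
\[
p[x]\ge\sum_i\left(a_i^2+\frac\epsilon2Q_i\right)+p'[b]\ge\frac78\sum_ia_i^2+p'[b].
\]
This gives $p[x]\ge1$ if $b\ne0$ or $\sum a_i^2\ge2$.
In the remaining case, $b=0$, one $a_i$ is $\pm1$, and the other $a_j$ vanish.
Then $s_i+\alpha_ia_i\in\bZ$, so $Q_i$ is a product of two consecutive integers.
Moreover $Q_j=s_j^2$ for $j\ne i$.
All $Q_j$ are therefore non-negative, and $p[x]\ge1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{big}]
We shall find a dense open subset $V^\circ\subset V$ and $\epsilon'>0$ such that
\begin{equation}\label{curves}
L\cdot C\ge\epsilon'\lambda\cdot C\quad\text{for every irreducible curve $C\subset V$ meeting $V^\circ$.}
\end{equation}
This is enough.
Indeed, $H=L+\lambda$ is ample, and (\ref{curves}) gives $H\cdot C\le cL\cdot C$ with $c=1+1/\epsilon'$.
Put $e=\dim V$, and apply this to general complete intersection curves.
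We get $H\cdot N_2\cdots N_e\cdot V\le cL\cdot N_2\cdots N_e\cdot V$ for ample classes $N_i$, and by continuity for nef ones.
Replacing the factors $H$ by $L$ one at a time yields $0<H^e\cdot V\le c^eL^e\cdot V$.

\smallskip
\emph{Step 1: the choice of $V^\circ$.}
The general points of $V$ have the form $[\sigma,\tau]$ for one cone $\sigma$.
We may assume that the vectors of $\sigma$ span the space of the last $h$ coordinates.
Then $\sigma=\sigma(p_0)$ for some rational $p_0\in\cR_h$. Write
\[
\tau=\begin{pmatrix}\tau_1&z\\{}^tz&\tau_2\end{pmatrix},\qquad\tau_1\in\bH_{g-h}.
\]
The class of $A_{\tau_1}$ is the image of the point in the Satake compactification.
On a dense open subset of $V$, it has a constant number $r$ of elliptic factors.
Thus we may take $\tau$ \emph{adapted}, meaning that
\[
\tau_1=\diag(\tau^{(1)},\dots,\tau^{(r)},\tau'),\qquad\tau^{(i)}\in\bH_1,\quad\tau'\in\bH_d,
\]
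where $A_{\tau'}$ has no elliptic factor. In particular $d\ne1$.
Apply Lemma~\ref{forms} at one point of this open set to obtain $F$, $k$, $m$.
If $d=0$, put $F=1$, $k=0$, $m=1$.
Let $V^\circ$ be the smaller dense open set where $F(\tau')\neq0$ and the point is not in $P_g$.
Fix a rational $\epsilon$ as in Lemma~\ref{ineq}, and put $\epsilon'=\min(\epsilon,12-k/m)$.

Let $C$ be a curve as in (\ref{curves}).
We replace $C$ by a finite cover of its normalization.
Let $C^\circ$ be the inverse image of $V^\circ$.
The monodromy permutes the finitely many vectors of $\sigma$ and the $r$ elliptic factors.
So we may assume that $C$ lifts to the stack, that the local monodromies are unipotent, and that the local adapted lifts $t\mapsto\tau(t)$ on $C^\circ$ differ by $\sigma_\bC$ and by the following group $G$.
It consists of the elements of $\Gamma_g$ which fix the vectors of $\sigma$ and preserve each block of $\tau_1$.
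On $C$ we then have $\lambda=\lambda_1+\dots+\lambda_r+\lambda'$, where the summands are the Hodge classes of these blocks.
All of them have non-negative degree.
Hence (\ref{curves}) follows once we prove that
\[
\mathcal{M}=(12-\epsilon)(\lambda_1+\dots+\lambda_r)+\frac km\lambda'-D
\]
has non-negative degree on $C$.

Fix a point of $C^\circ$.
Suppose that the $i$th row of $z$ at this point had all its entries in $\bZ+\tau^{(i)}\bZ$, for some $i\le r$.
Then an element of $G$ would make this row zero, and the point would lie in $P_g$.
So for each $i\le r$ there is a column $n(i)$ such that $z_i:=z_{i,n(i)}$ is not in $\bZ+\tau^{(i)}\bZ$ at this point.

\smallskip
\emph{Step 2: a semipositive metric over $C^\circ$.}
Let $\theta_{11}$ be the odd Jacobi theta function. For $(\omega,\zeta)\in\bH_1\times\bC$, put
\[
\vartheta(\omega,\zeta)=\log\left|\frac{\theta_{11}(\omega,\zeta)}{\eta(\omega)^3}\right|-\pi\frac{(\im\zeta)^2}{\im\omega}.
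\]
This function is periodic in $\zeta$ with respect to $\bZ+\omega\bZ$, and equals $-\infty$ exactly on this lattice.
Under $\mathrm{SL}_2(\bZ)$ it changes by $-\log|j|$.
Write $Y=\im\tau$ as in Lemma~\ref{ineq}. For adapted $\tau$, define
\[
u(\tau)=\sum_{i=1}^r\left(\log|\Delta(\tau^{(i)})|+\epsilon\,\vartheta(\tau^{(i)},z_i)\right)+\frac1m\log|F(\tau')|-2\pi\langle p_0,Y^*\rangle .
\]
The matrix $Y^*$ is $G$-invariant, since its inverse is the Hodge metric on the span of the vectors of $\sigma$.
Thus an element of $G$ changes $u$ by $(12-\epsilon)\sum\log|j_i|+\frac km\log|j'|$, where $j_i$ and $j'$ are the automorphy factors of the blocks.

For $p$ as in (C), consider the local function
\begin{equation}\label{weight}
u(\tau(t))+2\pi\langle p,Y(t)\rangle .
\end{equation}
It is unchanged if we move $\tau(t)$ by $\sigma_\bC$.
By (C), the functions (\ref{weight}) transform like the logarithms of the absolute values of the local expressions of a section of $\mathcal{M}$.
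So they are the local weights of a singular metric on $\mathcal{M}|_{C^\circ}$.

Take $p=0\oplus p_0$.
Let $Z_i$ be the $i$th row of $Z=\im z$, let $Z'$ consist of the last $d$ rows, and let $\xi_i$ be the $n(i)$th unit vector.
Then (\ref{weight}) is a positive combination of logarithms of absolute values of holomorphic functions, plus
\[
2\pi\sum_{i=1}^r\frac{(p_0-\frac\epsilon2\xi_i\,{}^t\xi_i)[{}^tZ_i]}{y_i}+2\pi\langle p_0,{}^tZ'Y'^{-1}Z'\rangle .
\]
This is a convex function of $(Y_1,Z)$, hence plurisubharmonic in $\tau$.
So the weights are subharmonic.
By Step~1 they are not identically $-\infty$.

\smallskip
\emph{Step 3: the punctures.}
It remains to show that the weights are bounded above near each point of $C\setminus C^\circ$, in a frame of $\mathcal{M}$ at that point.
They then extend to subharmonic functions, and $\deg\mathcal{M}\ge0$.

The local monodromy preserves each block of $\tau_1$.
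So we can choose an adapted symplectic basis in which the vanishing cycles lie in $\bZ^g$.
The germ of $C$ then lifts to a chart $U_{\tilde\sigma}$, where $\sigma$ is a face of $\tilde\sigma$.
After rescaling the local coordinate $t$, we can represent it by
\[
\tau(t)=\frac{\log t}{2\pi i}\,q+\tau^{\rm hol}(t).
\]
Here $q$ is an integral matrix in the relative interior of $\tilde\sigma$, and $\tau^{\rm hol}$ is holomorphic with $\tau^{\rm hol}(0)\in\bH_g$.
Put $\ell=-\frac1{2\pi}\log|t|$.
For small $t$ and some $\delta>0$, we have
\[
Y=\ell q+O(1),\qquad Y\ge\ell q+\delta I .
\]
Choose a rational $\tilde p\in\cR_g$ with $\tilde\sigma=\sigma(\tilde p)$.
The weight in a frame at $t=0$ is (\ref{weight}) with $p=\tilde p$, and
\begin{equation}\label{e1}
\langle\tilde p,Y\rangle=\ell\phi(q)+O(1)\le\phi(Y)+O(1).
\end{equation}

Since $y_i\ge\delta$, the product formulas for $\Delta$ and $\theta_{11}$ give
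\begin{equation}\label{e2}
\log|\Delta(\tau^{(i)})|\le-2\pi y_i+O(1),\qquad
\vartheta(\tau^{(i)},z_i)\le\pi y_i\alpha_i(1-\alpha_i)+O(1).
\end{equation}
Let $q'$ be the block of $q$ corresponding to $\tau'$.
Every Fourier index $T$ of $F$ lies in $m\cR_d$, so $\langle T,Y'\rangle\ge m\ell\phi(q')+\delta\operatorname{tr}T$.
The Fourier series of $F$ converges absolutely at $i\delta I$.
Also $\phi(Y')\le\ell\phi(q')+O(1)$, as we see by pairing $Y'$ with a form that computes $\phi(q')$. Hence
\begin{equation}\label{e3}
\frac1m\log|F(\tau')|\le-2\pi\phi(Y')+O(1).
\end{equation}
By (\ref{e2}), (\ref{e3}) and Lemma~\ref{ineq}, we have $u\le-2\pi\phi(Y)+O(1)$.
Together with (\ref{e1}), this bounds the weight from above.
\end{proof}

\begin{Corollary}\label{null}
Let $V\subset X_g$ be an irreducible subvariety of positive dimension.
If the fiber through a general point of $V$ meets $V$ in a finite set, then $L^{\dim V}\cdot V>0$.
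In particular, every irreducible curve of $L$-degree zero lies in a fiber.
\end{Corollary}

\begin{proof}
Let $r$ be maximal with $V\subset\mu(X_1^r\times X_{g-r})$.
Choose an irreducible $V'\subset X_1^r\times X_{g-r}$ mapping onto $V$, and let $V''$ be its projection to $X_{g-r}$.
By maximality, $V''\not\subset P_{g-r}$.
By the hypothesis, $V'\to V''$ is generically finite.
Since $\mu^*L$ is the pull-back of $L$ from $X_{g-r}$, the assertion follows from Proposition~\ref{big}.
\end{proof}

\section{The proof of finite generation}

Neighborhoods in this section are taken in the classical topology.
The formula in the next proof is modeled on the classical use of $E_2$ to make the Taylor coefficients of a Jacobi form modular (compare \cite[Section~3]{EZ}).

\begin{Proposition}\label{local}
Let $\Phi$ be a fiber.
There are an open neighborhood $W$ of $\Phi$ and a holomorphic map $f:W\to\bC^N$ such that $f^{-1}(0)=\Phi$ and a positive multiple of $L$ is trivial on $W$.
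\end{Proposition}

\begin{proof}
Write $\Phi=\mu(X_1^r\times\{x'\})$ with $x'\in X_d\setminus P_d$ and $d=g-r$.
Choose a point $u_0$ over $x'$ on the closed orbit of a chart $U_{\sigma'}$.

\smallskip
\emph{Step 1: equivariant coordinates.}
Put $\kappa=\frac{\pi i}6E_2$, where $E_2=1-24q-\cdots$.
For $\gamma=\left(\begin{smallmatrix}a&b\\c&e\end{smallmatrix}\right)\in\mathrm{SL}_2(\bZ)$ and $j=c\omega+e$, we have $\kappa(\gamma\omega)=j^2\kappa(\omega)+cj$.
Consequently the vectors $v(\omega)=\binom\omega1$ and $v^*(\omega)=\binom10+\kappa(\omega)v(\omega)$ satisfy
\begin{equation}\label{frame}
\gamma v(\omega)=j\,v(\gamma\omega),\qquad\gamma v^*(\omega)=j^{-1}v^*(\gamma\omega).
\end{equation}

Put
\[
\Omega=\diag(\tau^{(1)},\dots,\tau^{(r)},\tau'),\qquad K=\diag(\kappa(\tau^{(1)}),\dots,\kappa(\tau^{(r)}),0),
\]
where $\tau'\in\bH_d$.
Let $w$ be a small symmetric $g\times g$ matrix whose $r+1$ diagonal blocks vanish.
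Define the symmetric matrix
\[
\Psi(\Omega,w)=\Omega+w(1+Kw)^{-1}.
\]
It is characterized by
\begin{equation}\label{lagr}
\binom\Omega1+\binom{1+\Omega K}{K}w=\binom{\Psi}{1}(1+Kw).
\end{equation}

Let $\gamma\in\mathrm{SL}_2(\bZ)^r\subset\Gamma_g$.
Put $J=\diag(j_1,\dots,j_r,1)$ and $w_\gamma=J^{-1}wJ^{-1}$, and let $K_\gamma$ be the matrix $K$ for $\gamma\Omega$.
By (\ref{frame}), multiplying the left hand side of (\ref{lagr}) by $\gamma$ gives the same expression for $(\gamma\Omega,w_\gamma)$, multiplied on the right by $J$. Therefore
\begin{equation}\label{equiv}
\gamma\Psi(\Omega,w)=\Psi(\gamma\Omega,w_\gamma),\qquad
j(\gamma,\Psi)=\det J\cdot\frac{\det(1+K_\gamma w_\gamma)}{\det(1+Kw)} .
\end{equation}

\smallskip
\emph{Step 2: a finite cover of a neighborhood of $\Phi$.}
Let $M$ be the compact modular curve of full level $3$.
The rule $w\mapsto w_\gamma$ defines a vector bundle $\cN$ over $M^r\times U_{\sigma'}$, with the $w_{ij}$ as fiber coordinates at the cusp $i\infty$.
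Let $\tilde\Phi$ be the compact subset $M^r\times\{u_0\}$ of its zero section.

We claim that $\Psi$ induces a holomorphic map $\nu$, with discrete fibers, from a neighborhood of $\tilde\Phi$ in $\cN$ to $X_g$.
By (\ref{equiv}), it suffices to check this near a point where each $\tau^{(i)}$ lies in $\bH_1$ or equals $i\infty$.
Let $\sigma$ be the sum of $\sigma'$ and one ray for each cusp.
Put $q_i=\ee(\tau^{(i)})$.
The matrix $w(1+Kw)^{-1}=w+O(w^2)$ is a holomorphic function of $(q_1,\dots,q_r,w)$, also at the cusps.
The point $\Psi\in U_\sigma$ is the translate of $\Omega\in U_\sigma$ by the corresponding element of the torus.

The toric variety of $\sigma$ is the product of that of $\sigma'$ with a smooth variety, whose coordinates come from the $q_i$ and the off-diagonal blocks.
On the smooth factor, $\Psi$ is a local isomorphism at $w=0$.
On the other factor it acts by torus translations.
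Hence $\Psi$ is a local isomorphism onto $U_\sigma$ in the coordinates $q_i$, $w$, and $u\in U_{\sigma'}$.
The local coordinate of $M$ at the cusp is $q_i^{1/3}$, so the claim follows from (A).

Clearly $\nu(\tilde\Phi)=\Phi$. We show that $\nu^{-1}(\Phi)=\tilde\Phi$ near $\tilde\Phi$.
Suppose that $n_l$ tends to $n\in\tilde\Phi$ and that $\nu(n_l)=\nu(n_l')$ with $n_l'\in\tilde\Phi$.
Passing to a subsequence, we may assume that $n_l'$ tends to some $n'\in\tilde\Phi$.
By (B), we may also assume that a single $\gamma$ carries $\Psi(n')$ to $\Psi(n)$ and $\Psi(n_l')$ to $\Psi(n_l)$.
By Lemma~\ref{unique}, $\gamma$ permutes the first $r$ blocks and preserves the last one, where it fixes $u_0$.
Thus it preserves the locus $\{w=0,\ u=u_0\}$, and $n_l\in\tilde\Phi$ for large $l$.

Take a small relatively compact neighborhood $\cN_0$ of $\tilde\Phi$.
Let $W$ be the connected component of $X_g\setminus\nu(\partial\cN_0)$ containing $\Phi$, and put $\cN'=\cN_0\cap\nu^{-1}(W)$.
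Then $\nu:\cN'\to W$ is proper with discrete fibers, between normal spaces of the same dimension.
So it is a finite branched covering, and $\nu^{-1}(\Phi)=\tilde\Phi$.

\smallskip
\emph{Step 3: functions and a frame.}
Consider the following holomorphic functions on $\cN'$:
\begin{itemize}
\item finitely many functions on $U_{\sigma'}$ which cut out $u_0$;
\item $w_{ij}^{12}G(\tau^{(i)})G'(\tau^{(j)})$ for $i<j\le r$;
\item $w_{ij}^{12}G(\tau^{(i)})$ for $i\le r<j$.
\end{itemize}
Here $G$ and $G'$ run through $\Delta$ and $E_4^3$, which have no common zero on $M$.
The common zero set of these functions is $\tilde\Phi$.
Since $W$ is normal, the coefficients of their characteristic polynomials with respect to $\nu$ are holomorphic on $W$.
The non-leading coefficients define a map $f$ with $f^{-1}(0)=\Phi$.

Choose a rational $p'\in\cR_d$ with $\sigma'=\sigma(p')$, and a sufficiently divisible $m$. Put
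\[
s=\Bigl(\det(1+Kw)^{12}\prod_{i=1}^r\Delta(\tau^{(i)})\Bigr)^m\ee(m\langle p',\tau'\rangle).
\]
By (\ref{equiv}), $\gamma\in\mathrm{SL}_2(\bZ)^r$ multiplies $s$ by $j(\gamma,\Psi)^{12m}$.
In the chart $U_\sigma$ of Step~2, $s$ is a unit times $\ee(m\langle I_r\oplus p',\Psi\rangle)$.
By (C), $s$ is therefore a nowhere vanishing section of $\nu^*(mL)$.
Its norm trivializes a positive multiple of $L$ on $W$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Since $L$ is trivial on $X_1$, we may assume $g\ge2$.
Let $\pi:X_g\to Y$ be the topological quotient whose points are the fibers.
The equivalence relation is the union over $r$ of the images of $X_1^r\times X_1^r\times X_{g-r}$, so it is closed.
Hence $Y$ is compact and Hausdorff.

Let $\Phi$ be a fiber, and take $f:W\to\bC^N$ as in Proposition~\ref{local}.
The union of the lines not contained in $W$ is compact and disjoint from $\Phi$.
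Choose a relatively compact neighborhood $W_1\subset W$ of $\Phi$ disjoint from this union.
Choose a ball $B$ about $0$ disjoint from $f(\partial W_1)$, and put $W_2=W_1\cap f^{-1}(B)$.
Then $f:W_2\to B$ is proper.

A line which meets $W_2$ lies in $W$, so $f$ is constant on it.
It therefore misses $\partial W_1$ and lies in $W_2$.
Thus $W_2$ is a union of fibers, and $f$ is constant on each of them.
Conversely, let $S$ be a connected component of a level set of $f|_{W_2}$.
It is projective by Chow's theorem, and a multiple of $L$ is trivial on it.
Any two distinct points of $S$ are joined by a chain of irreducible curves in $S$.
So $S$ lies in one fiber by Corollary~\ref{null}.

The Stein factorization of $f|_{W_2}$ now makes $\pi(W_2)$ a normal complex space with structure sheaf $\pi_*\mathcal{O}$.
As this sheaf does not depend on $f$, these structures glue.
Hence $Y$ is a compact normal complex space, and $\pi$ is holomorphic.
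Finitely many sets $W_2$ cover $X_g$, and a multiple of $L$ is trivial on each.
So $mL=\pi^*H$ for some $m>0$ and some line bundle $H$ on $Y$.

The map $\pi$ is an isomorphism outside $P_g$.
Thus $Y$ is Moishezon, and so it is a proper algebraic space \cite[Theorem~7.3]{Ar}.
Let $Y'\subset Y$ be an irreducible subspace of positive dimension.
Cutting a component of $\pi^{-1}(Y')$ by general hyperplanes, we find an irreducible $V\subset X_g$ mapping generically finitely onto $Y'$.
Corollary~\ref{null} gives $H^{\dim Y'}\cdot Y'>0$.
By the Nakai--Moishezon criterion for algebraic spaces \cite[Theorem~3.11]{Ko}, $H$ is ample.
Hence $L$ is semiample, and its section ring $R_g$ is finitely generated.
\end{proof}

\section{Components of genus two}

The coordinates of Proposition~\ref{local} exist because $E_2$ provides a suitable connection in genus one.
In genus two, a contraction would provide a connection which cannot exist.

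\begin{proof}[Proof of Theorem~\ref{keel}]
Let $C$ be a smooth curve of genus $2$.
Let $C[3]$ be the blow-up of $C^3$ along the small diagonal.
It parametrizes stable curves with marked points $x_0,x_1,x_2$ and main component $C$.
Its exceptional divisor is $C\times\Mb_{0,4}$.

We define $\iota:C[3]\to\Mb_{g,1}$ by keeping $x_0$ as the marked point.
If $g=3$, we identify $x_1$ with $x_2$.
If $g>3$, we attach a fixed two-pointed curve of genus $g-3$ at $x_1$ and $x_2$.
On the exceptional divisor, $\iota^*\psi$ is the pull-back of a class of degree $1$ on $\Mb_{0,4}$.
So $f\circ\iota$ is constant on each $C\times\{\rho\}$.
We shall show that it is constant on $C\times\Mb_{0,4}$, which proves the theorem.

Fix $\rho_0\in M_{0,4}$.
Embed a neighborhood of the point $f(\iota(C\times\{\rho_0\}))$ in an affine space.
Let $F$ be a coordinate function, pulled back to a neighborhood of $C\times\{\rho_0\}$ in $C[3]$.
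A local coordinate $\zeta$ on $C$ gives local coordinates
\[
t=\zeta(x_0),\qquad\varepsilon=\zeta(x_2)-\zeta(x_0),\qquad\rho=\frac{\zeta(x_1)-\zeta(x_0)}{\varepsilon}
\]
on $C[3]$, in which the exceptional divisor is $\varepsilon=0$. Write
\[
F=F_0(\rho)+\varepsilon F_1(t,\rho)+O(\varepsilon^2).
\]
For another coordinate $\tilde\zeta=\varphi(\zeta)$, we have
\[
\tilde\varepsilon=\varphi'(t)\varepsilon+O(\varepsilon^2),\qquad
\tilde\rho=\rho+\frac{\varphi''(t)}{2\varphi'(t)}\rho(\rho-1)\varepsilon+O(\varepsilon^2).
\]
Comparing the coefficients of $\varepsilon$ in the two expansions of $F$, we obtain
\[
F_1\,d\zeta-\tilde F_1\,d\tilde\zeta=\tfrac12\rho(\rho-1)F_0'(\rho)\,d\log\frac{d\tilde\zeta}{d\zeta}.
\]

Suppose $F_0'(\rho)\ne0$ for some $\rho$ near $\rho_0$.
After division by the constant $\frac12\rho(\rho-1)F_0'(\rho)$, the forms $F_1\,d\zeta$ define a holomorphic connection on the canonical bundle of $C$.
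This is impossible, because that bundle has degree $2$.
Hence $F_0'=0$.
So $f\circ\iota$ is locally constant on $C\times M_{0,4}$, and therefore constant on $C\times\Mb_{0,4}$.
\end{proof}

\end{document}
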